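\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Csp}{CSP}
\DeclareMathOperator{\Qcsp}{QCSP}
\DeclareMathOperator{\mx}{mx}
\DeclareMathOperator{\mi}{mi}
\DeclareMathOperator{\pp}{pp}
\DeclareMathOperator{\lele}{ll}
\DeclareMathOperator{\Betw}{Betw}
\DeclareMathOperator{\Cycl}{Cycl}
\DeclareMathOperator{\Sep}{Sep}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Hu}{H^{\uparrow}}
\newcommand{\Hd}{H^{\downarrow}}
\newcommand{\Du}{D^{\uparrow}}
\newcommand{\Dd}{D^{\downarrow}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\title{The Complete Classification of Quantified Temporal Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

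\begin{abstract}
A \emph{temporal constraint language} consists of finitely many relations with a first-order definition in $(\Q;<)$. We prove that the quantified constraint satisfaction problem of every such language is in P, NP-complete, coNP-complete, or PSPACE-complete, and we describe the borders between the four cases. In particular, the problem is in P for languages preserved by the operation $\mi$, and the NP-complete case arises only from equality languages.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a structure with a finite relational signature. An instance of the \emph{quantified constraint satisfaction problem} $\Qcsp(\Gamma)$ is a sentence $\mathsf Q_1v_1\dots\mathsf Q_nv_n\,\phi$, where each $\mathsf Q_i$ is $\exists$ or $\forall$, and $\phi$ is a conjunction of atomic formulas, the \emph{constraints}. The task is to decide whether the sentence holds in $\Gamma$. With existential quantifiers only, we obtain $\Csp(\Gamma)$. We call $\Gamma$ a \emph{temporal constraint language} if its domain is $\Q$ and its relations are first-order definable in $(\Q;<)$. It is an \emph{equality language} if they are definable from $=$ alone. For temporal $\Gamma$ only the order of the chosen values matters, so $\Qcsp(\Gamma)$ is in PSPACE.

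Bodirsky and K\'ara~\cite{BK} showed that a temporal CSP is in P if the language is preserved by a constant operation, by one of $\min$, $\mi$, $\mx$, $\lele$, or by a dual of these, and that it is NP-complete otherwise. Bodirsky, Chen and Wrona~\cite{BCW} proved that $\min$ and $\mx$ also make the QCSP tractable. They asked whether $\mi$ does, and how hard the QCSP becomes outside the tractable classes. Classifications are known for the following fragments:
\begin{enumerate}
\item equality languages, completely~\cite{BC,ZMW};
\item positive languages, completely~\cite{CW1,CW2};
\item Ord-Horn languages, as in P or coNP-hard~\cite{ChenW,W14,RSW};
\item dually-closed languages, as in P, NP-hard or coNP-hard~\cite{W21}.
\end{enumerate}
It was not clear which complexities to expect in general. Over finite domains there are QCSPs that are complete for DP and for $\Theta^P_2$~\cite{ZM}.

In this article we classify all temporal QCSPs.

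\begin{theorem}\label{thm:main}
For every temporal constraint language $\Gamma$, the problem $\Qcsp(\Gamma)$ is in P, NP-complete, coNP-complete, or PSPACE-complete.
\end{theorem}

Two more precise results lie behind this theorem. The first says that, outside the known case of equality languages, the order may be added for free.

\begin{theorem}\label{thm:order}
If a temporal constraint language $\Gamma$ is not an equality language, then $\Qcsp(\Gamma)$ and $\Qcsp(\Gamma,<)$ are both in P or are polynomial-time equivalent.
\end{theorem}

To state the second, we say that $\Gamma$ \emph{defines} a relation if the relation is given by a formula built from atomic formulas of $\Gamma$ with $\wedge$, $\exists$ and $\forall$. For ${\circ}\in\{<,\le,=,\ge,>\}$ let
\begin{align*}
G_\circ(t,y,u)&\;\equiv\;(y=t\Rightarrow u\circ t),\\
\Hu(t,y,u,v)&\;\equiv\;t<u\wedge t<v\wedge(y=t\Rightarrow u>v),\\
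\Hd(t,y,u,v)&\;\equiv\;u<t\wedge v<t\wedge(y=t\Rightarrow u>v).
\end{align*}
We call $\Gamma$ \emph{wild} if it defines one of $\Hu$, $\Hd$, $G_=$, or both $G_\le$ and $G_>$, or both $G_\ge$ and $G_<$. Otherwise it is \emph{tame}.

\begin{theorem}\label{thm:borders}
Let $\Gamma$ be a temporal constraint language that contains $<$.
\begin{itemize}
\item If $\Gamma$ is preserved by $\min$, $\mi$, $\mx$, or one of their duals, then $\Qcsp(\Gamma)$ is in P.
\item If $\Gamma$ is tame and preserved by $\lele$ or its dual, then $\Qcsp(\Gamma)$ is in P or coNP-complete.
\item In all other cases $\Qcsp(\Gamma)$ is PSPACE-complete.
\end{itemize}
\end{theorem}

The border within the second case is described at the end of Section~\ref{sect:tract}. These results answer the two questions of~\cite{BCW} mentioned above, and the three questions at the end of~\cite{RSW}.

Several ingredients come from earlier work. We build solutions from the bottom up, as in the algorithms of~\cite{BK,BKll}. A test in which the later universal variables are set equal to one chosen variable was used for $G_\le$ by Rydval, Semani\v{s}inov\'a and Wrona~\cite{RSW}. Our PSPACE-hardness proofs combine the reuse of a subformula, as in~\cite{SM}, with the encoding of truth values by conditional equalities from~\cite{BC,ZMW}.

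\section{Temporal Constraint Languages}

All languages from now on are temporal. Adding finitely many definable relations does not change the complexity of the QCSP~\cite{BC}. The \emph{dual} of a relation, operation or statement is obtained by reversing the order.

We regard tuples as assignments of values to variables. The \emph{levels} of a tuple are the classes of variables with the same value. Its \emph{min-set on $S$} is the set of variables that attain the least value in $S$. A \emph{min-set of $R$ on $S$} is the min-set on $S$ of some tuple in $R$. For sets of variables, $X<Y$ means that $x<y$ for all $x\in X$ and $y\in Y$. A relation $R$ \emph{admits} $\psi$ if $R\wedge\psi$ is satisfiable, and \emph{entails} $\psi$ if all its tuples satisfy $\psi$.

We need only the following properties of the operations $\pp$, $\mi$ and $\lele$ of~\cite{BK}. A relation is preserved by $\pp$ if and only if it is a conjunction of clauses
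\begin{equation}\label{eq:pp}
x\ne y_1\vee\dots\vee x\ne y_k\vee x\ge z_1\vee\dots\vee x\ge z_l;
\end{equation}
see~\cite{BCW}. If $R$ is preserved by $\mi$, then it is preserved by $\pp$, and its min-sets on any set $S$ are closed under non-empty intersections~\cite{BK}.

Let $a,b$ be tuples, and let $L$ consist of some lowest levels of $a$ (possibly none or all). To \emph{combine $a$ with $b$ at $L$}, put $L$ below the other variables, order $L$ by $a$ with ties broken by $b$, and order the other variables by $b$ with ties broken by $a$. A relation is preserved by $\lele$ if and only if it is closed under such combinations. If $L$ contains all variables, we say that $a$ is \emph{refined} by $b$. Both $\pp$ and $\lele$ can be chosen surjective. So if one of them preserves $\Gamma$, it preserves every definable relation.

A relation is \emph{Ord-Horn} if it is a conjunction of clauses $x_1\ne y_1\vee\dots\vee x_k\ne y_k\vee u\ge v$, where the last literal may be absent. Ord-Horn relations are preserved by $\lele$ and its dual~\cite{BKll}. A relation is \emph{positive} if it is preserved by all non-decreasing maps or, equivalently, can be written with $\le$, $\wedge$ and $\vee$.

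\begin{observation}\label{obs}
Let $R$ be a non-empty relation, preserved by $\pp$ in (a) and by $\lele$ in (b)--(e).
\begin{enumerate}
\item[(a)] If every level of $a$ is a min-set of $R$ on the set of variables at or above that level, then $a\in R$.
\item[(b)] $R$ has a \emph{generic} tuple, that is, one that satisfies only the equalities entailed by $R$.
\item[(c)] Suppose that for each level $M$ of $a$, some tuple of $R$ satisfies all equalities of $a$ and has $M$ below all variables that are above $M$ in $a$. Then $a\in R$.
\item[(d)] If $R$ admits $z<Z$ for each $z\in L$, then it admits $L<Z$.
\item[(e)] If $R$ is Ord-Horn, its generic tuples are the linear extensions of the partial order that $R$ entails on the classes of entailed equalities.
\end{enumerate}
\end{observation}

\begin{proof}
Items (a) and (e) follow from the form of the clauses. For (b), refine repeatedly. For (c), combine the given tuples from the bottom up. For (d), combine repeatedly at the set of variables below $Z$.
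\end{proof}

We will use the relations
\begin{align*}
\Betw(x,y,z)&\equiv x<y<z\vee z<y<x,\\
\Cycl(x,y,z)&\equiv x<y<z\vee y<z<x\vee z<x<y,\\
T_3(x,y,z)&\equiv x=y<z\vee x=z<y.
\end{align*}
Moreover, $\Sep(x,y,u,v)$ says that the four values are distinct and exactly one of $u,v$ lies between $x$ and $y$. Let $\Du$ be $\Hu$ with the additional condition $y<\{u,v\}$, and let $\Dd$ be $\Hd$ with the additional condition $\{u,v\}<y$.

The following two propositions collect the known results that we rely on.

\begin{proposition}[\cite{BK}, Theorem 20 and the proof of Theorem 50; \cite{BKll}]\label{prop:bk}\leavevmode
\begin{enumerate}
\item[(a)] Every language has a constant endomorphism, is an equality language, or defines one of $<$, $\Betw$, $\Cycl$, $\Sep$.
\item[(b)] A language containing $<$ is preserved by one of $\min$, $\mi$, $\mx$, $\lele$ or their duals, or defines one of $\Betw$, $\Cycl$, $\Sep$, $T_3$ or the dual of $T_3$.
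\item[(c)] If $\Gamma$ is preserved by $\lele$, then $\Csp(\Gamma)$ is in P.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:known}\leavevmode
\begin{enumerate}
\item[(a)] If $\Gamma$ is preserved by $\min$ or $\mx$, then $\Qcsp(\Gamma)$ is in P~\cite{BCW}.
\item[(b)] The QCSP of an equality language is in P, NP-complete, or PSPACE-complete. It is PSPACE-complete for $(\Q;G_=)$~\cite{BC,ZMW}.
\item[(c)] Let $\Gamma$ be positive and not an equality language. Then all its relations are conjunctions of clauses $x\ge z_1\vee\dots\vee x\ge z_l$, or the dual statement holds, or $\Qcsp(\Gamma)$ is PSPACE-complete~\cite{CW1,CW2}.
\item[(d)] The QCSP is in P for every finite set of relations of the form $\bigvee_i p\ne y_i\vee p>q\vee\bigvee_j q\ne z_j$~\cite{ChenW}.
\item[(e)] The QCSP of an Ord-Horn language is in P or coNP-hard~\cite{RSW}.
\end{enumerate}
\end{proposition}

We view an instance $\mathsf Q_1v_1\dots\mathsf Q_nv_n\,\phi$ as a game between an existential player EP and a universal player UP. Let $V_l=\{v_1,\dots,v_l\}$ and $V=V_n$. Let $R_l$ be the relation on $V_l$ defined by $\mathsf Q_{l+1}v_{l+1}\dots\mathsf Q_nv_n\,\phi$. The relation $\cP=\bigwedge_{l}R_l$ on $V$ is definable, and we call its tuples \emph{valid plays}. Every initial part of a valid play can be continued to a valid play, whatever UP does.

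A \emph{move} for a universal variable $y=v_{l+1}$ is one of the formulas $y<V_l$, $y>V_l$, or $y=t$ with $t\in V_l$. A \emph{history} is a conjunction of moves for distinct variables. If the instance is true, then $\cP$ admits every history. For a move $m$ we write $R^m$ for $\exists y\,(R\wedge m)$.

\begin{observation}\label{obs:moves}
Let $R(V_l,y)$ be preserved by $\lele$. If $a\in R^{y<V_l}\wedge R^{y>V_l}$, then $(a,c)\in R$ for every value $c$ not occurring in $a$. Hence $\forall y\,R=\bigwedge_mR^m$.
\end{observation}

\begin{proof}
Combine the extension with $y>V_l$ with the extension with $y<V_l$ at the set of variables below $c$.
\end{proof}

\section{Hardness Results}

In this section, we prove the following theorem and two coNP-hardness results.

\begin{theorem}\label{thm:hard}
Let $\Gamma$ contain $<$. If $\Gamma$ is wild, or defines $\Betw$, $\Cycl$, $\Sep$, $T_3$ or the dual of $T_3$, then $\Qcsp(\Gamma)$ is PSPACE-hard.
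\end{theorem}

By duality and Proposition~\ref{prop:known}(b), it follows from Lemmas~\ref{lem:H}, \ref{lem:GG}, \ref{lem:betw} and~\ref{lem:T3}. We reduce from the truth or the falsity of a quantified Boolean formula with variables $\xi_1,\dots,\xi_m$, quantified in this order.

\begin{lemma}\label{lem:H}
$\Qcsp(\Q;<,\Hu)$ is PSPACE-hard.
\end{lemma}

\begin{proof}
Let the matrix be in 3-DNF. We use outermost existential variables $t<f$ and universal variables $y_1,\dots,y_m$. All other variables are constrained to be above $f$. The literal $\xi_i$ \emph{holds} if $y_i=t$, and $\neg\xi_i$ holds if $y_i=f$. Write $[\xi_i](u,v)$ for $\Hu(t,y_i,u,v)$ and $[\neg\xi_i](u,v)$ for $\Hu(f,y_i,u,v)$.

Let $p_m(y_1,\dots,y_m)$ say that all literals of some term hold. Let $p_{i-1}$ be the conjunction (if $\xi_i$ is universal) or disjunction (otherwise) of $p_i(\dots,t)$ and $p_i(\dots,f)$. Note that $p_i(\dots,c)$ with $c\notin\{t,f\}$ implies both. We construct formulas $\Theta_i(u,v)$ equivalent to $p_i\Rightarrow u>v$.

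For $\Theta_m$, take the conjunction over all terms $\ell_1\wedge\ell_2\wedge\ell_3$ of
\[\exists u_1,u_2\,\big([\ell_1](u,u_1)\wedge[\ell_2](u_1,u_2)\wedge[\ell_3](u_2,v)\big).\]
If $\xi_i$ is existential, let $\Theta_{i-1}=\forall y_i\,\Theta_i$. Otherwise let $\Theta_{i-1}(u,v)$ be
\[\exists w\forall y_i\exists u',v'\big(\Theta_i(u',v')\wedge[\xi_i](u,u')\wedge[\xi_i](v',w)\wedge[\neg\xi_i](w,u')\wedge[\neg\xi_i](v',v)\big).\]
The part after $\forall y_i$ is equivalent to $p_i\Rightarrow u>w$ for $y_i=t$, and to $p_i\Rightarrow w>v$ for $y_i=f$. It is true for all other values. So $\Theta_{i-1}$ is as required. The size is polynomial, and $\exists t,f,u,v\,(t<f<u<v\wedge\Theta_0(u,v))$ is true if and only if the Boolean formula is false.
\end{proof}

A \emph{test at $t$} is a formula $C$ built from atoms $y=t$, for various variables $y$, with $\wedge$ and $\vee$.

\begin{lemma}\label{lem:tests}
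Let $\Gamma$ define $<$ and $G_\le$, and let $C$ be a test at $t$. Then $C\Rightarrow u\le t$ and $C\Rightarrow u<t$ have definitions of size $O(|C|)$. If $\Gamma$ also defines $G_>$, the same holds for $C\Rightarrow u>t$.
\end{lemma}

\begin{proof}
Note that $u\le t$ is $G_\le(t,t,u)$. We define $C\Rightarrow u\le t$ by induction. For $C_1\vee C_2$ take the conjunction of the two definitions. For $C_1\wedge C_2$ take
\[\exists g\,\big(g\ge t\wedge(C_1\Rightarrow g\le t)\wedge(C_2'\Rightarrow u\le g)\big),\]
where $C_2'$ is $C_2$ with $g$ in place of $t$. If $C_1$ holds then $g=t$, and otherwise a new value for $g$ falsifies $C_2'$. The other two relations are $\exists g\,(u<g\wedge(C\Rightarrow g\le t))$ and $\exists g\,(g\ge t\wedge(C\Rightarrow g\le t)\wedge G_>(t,g,u))$.
\end{proof}

\begin{lemma}\label{lem:GG}
$\Qcsp(\Q;<,G_\le,G_>)$ is PSPACE-hard.
\end{lemma}

\begin{proof}
Let the matrix be in CNF. For a set $A$ of literals, let $A^{i,b}$ arise by removing both literals of $\xi_i$ and inserting the one that is true for $\xi_i=b$. Let $p_m(A)$ say that $A$ meets every clause. Let $p_{i-1}(A)$ be the conjunction or disjunction of $p_i(A^{i,0})$ and $p_i(A^{i,1})$, according to the quantifier of $\xi_i$. All $p_i$ are monotone, and $p_0$ is the truth value of the formula.

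For a tuple $\bar c$ of variables indexed by the literals, put $[z,\bar c]=\{\ell\mid c_\ell=z\}$. We construct $\Theta_i(z,w,\bar c)$ equivalent to $p_i([z,\bar c])\Rightarrow z<w$. Lemma~\ref{lem:tests} provides $\Theta_m$. The formula $\Theta_{i-1}$ will consist of one copy of $\Theta_i$ and $O(m)$ further constraints. This suffices, since $\exists z,w,\bar c\,(w<z\wedge\Theta_0)$ is true if and only if the Boolean formula is false.

Let $\kappa(z,\bar c,\bar y)$ be the test $\bigwedge_\ell(y_\ell=z\vee c_\ell=z)$. It says that every $\ell$ with $y_\ell\ne z$ lies in $[z,\bar c]$. By monotonicity, for $s\ne z$,
\begin{equation}\label{eq:copy}
\exists\bar y\,\big(\kappa(z,\bar c,\bar y)\wedge p_i([s,\bar y])\big)\quad\Longleftrightarrow\quad p_i([z,\bar c]).
\end{equation}

\emph{Two conditions from one copy.} Let $\Sigma(z_1,w_1,\bar c_1,z_2,w_2,\bar c_2)$ be
\begin{multline*}
\forall e_1,e_2\exists s\forall\bar y\exists w'\Big(\Theta_i(s,w',\bar y)\wedge\bigwedge_{r=1,2}(e_r=w_r\Rightarrow w_r<s)\\
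{}\wedge\bigwedge_{r=1,2}\big(e_{3-r}=z_r\wedge\kappa(z_r,\bar c_r,\bar y)\Rightarrow w'<z_r\big)\Big).
\end{multline*}
We claim that for distinct $z_1,w_1,z_2,w_2$, it is equivalent to $\bigwedge_r\big(p_i([z_r,\bar c_r])\Rightarrow w_r<z_r\big)$.

Suppose that $\Sigma$ and $p_i([z_r,\bar c_r])$ hold. UP plays $e_r=w_r$ and $e_{3-r}=z_r$, so $w_r<s$. Either $s=z_r$, or UP forces $s<w'<z_r$ by \eqref{eq:copy}. Hence $w_r<z_r$.

For the converse, call $w_r$ active if $e_r=w_r$, and $z_r$ active if $e_{3-r}=z_r$. If no $z_r$ is active, EP chooses $s<w'$ large. If no $w_r$ is active, she chooses $s<w'$ small. Since $w_r$ and $z_{3-r}$ cannot both be active, in the remaining case exactly $w_r$ and $z_r$ are active, for one $r$. She chooses $s>w_r$ with $s\ne z_r$, and with $s<z_r$ if $p_i([z_r,\bar c_r])$ holds. By \eqref{eq:copy}, $w'$ is bounded from both sides only when $s<z_r$. This proves the claim.

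\emph{The quantifier.} Let $\kappa_b$ be the test saying that every $\ell$ with $y_\ell\ne z$ lies in $[z,\bar c]^{i,b}$. Put $\tau_1=\kappa_0$ and $\tau_2=\kappa_1$ if $\xi_i$ is universal, and $\tau_1=\tau_2=\kappa_0\vee\kappa_1$ otherwise. Call $\tau_r$ \emph{passable} if, for $s\ne z$, some $\bar y$ satisfies $\tau_r(z,\bar c,\bar y)\wedge p_i([s,\bar y])$. As in \eqref{eq:copy}, $p_{i-1}([z,\bar c])$ holds if and only if both tests are passable. Let $\Theta_{i-1}(z,w,\bar c)$ be
\begin{multline*}
\exists z_1\forall\bar y_1\exists w_1,z_2\forall\bar y_2\exists w_2\Big(z_1<w\wedge z_2<w_1\wedge\Sigma(z_1,w_1,\bar y_1,z_2,w_2,\bar y_2)\\
{}\wedge\Delta\wedge\big(\tau_1(z,\bar c,\bar y_1)\wedge\tau_2(z,\bar c,\bar y_2)\Rightarrow z<w_2\big)\Big).
\end{multline*}
Here $\Delta$ says that $z_1,w_1,z_2,w_2$ are distinct; note that $\forall u\,G_>(t,y,u)$ defines $t\ne y$.

Suppose that both tests are passable and $\Theta_{i-1}$ holds. If $z_1=z$, then $z<w$. Otherwise UP passes $\tau_1$ and forces $w_1<z_1$. If now $z_2=z$, then $z<w$. Otherwise he passes $\tau_2$ and forces $z<w_2<z_2<w_1<z_1<w$.

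Conversely, if $z<w$, EP chooses this last chain. If $\tau_1$ is not passable, she chooses $z_1<w$ with $z_1\ne z$. If then $p_i([z_1,\bar y_1])$ fails, she takes $w_1>z_2>w_2>\max(z,z_1)$. Otherwise $\tau_1$ fails, and she takes $w_2<z_2<w_1<z_1$. If $\tau_2$ is not passable, she chooses $z_2<w_1<z_1<w$ with $z_2\ne z$. She then takes $w_2$ large if $p_i([z_2,\bar y_2])$ fails, and $w_2<z_2$ otherwise.
\end{proof}

\begin{lemma}\label{lem:betw}
$\Qcsp(\Q;\rho)$ is PSPACE-hard for $\rho\in\{\Betw,\Cycl,\Sep\}$.
\end{lemma}

\begin{proof}
Using outermost existential parameters, we first define a set $X\subseteq\Q$, a dense order $\prec$ without endpoints on $X$, and the relation $x\prec y\vee u\prec v$. All quantifiers in this proof are existential and range over $X$. Note that $\rho$ defines $\ne$.

For $\Cycl$, let $X=\Q\setminus\{p\}$ and $x\prec y\equiv\Cycl(p,x,y)$. On $X$, the relation $\Cycl$ is the cyclic order of $\prec$. The formula
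\[B(a,b,c)=\exists a',c'\,(c\prec c'\wedge a'\prec a\wedge\Cycl(c',b,a'))\]
defines $b\prec a\vee c\prec b$. Then $\exists z\,(B(y,x,z)\wedge B(v,z,x)\wedge B(z,v,u))$ defines $x\prec y\vee u\prec v$.

For $\Betw$, let $X=\Q$. For $\Sep$, let $X=\Q\setminus\{p\}$, and use in place of $\Betw(x,y,z)$ the formula $\Sep(p,y,x,z)$, which is betweenness for the order just described. The formula
\[O(x,y,u,v)=\exists w,w'\,\big(\Betw(x,y,w)\wedge\Betw(y,w,w')\wedge\Betw(u,v,w)\wedge\Betw(v,w,w')\big)\]
says that $(x,y)$ and $(u,v)$ are both increasing or both decreasing. With parameters $a\ne b$, put $x\prec y\equiv O(a,b,x,y)$. The disjunction is defined by
\[\exists x',y',u',v'\,(x\prec x'\wedge y'\prec y\wedge u\prec u'\wedge v'\prec v\wedge O(x',y',v',u')).\]

A longer disjunction $\bigvee_{j=1}^k x_j\prec y_j$ is defined by $\exists z_0,\dots,z_k\,(z_0\prec z_k\wedge\bigwedge_j(x_j\prec y_j\vee z_j\prec z_{j-1}))$. So all positive combinations of strict inequalities are available. One of them is the formula $\theta(t,\bar w)$, which says that $t,\bar w$ are distinct and $\rho(t,\bar w)$ fails.

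For $t,u,v\in X$ and arbitrary $y\in\Q$, the formula $\exists\bar w\,(\rho(y,\bar w)\wedge(\theta(t,\bar w)\vee v\prec u))$ is equivalent to $y=t\Rightarrow v\prec u$. Indeed, if $y\ne t$, suitable points $\bar w$ close to $y$ satisfy both $\rho(y,\bar w)$ and $\theta(t,\bar w)$. The reduction of Lemma~\ref{lem:H} uses universal variables only as the second argument of $\Hu$, so it applies.
\end{proof}

\begin{lemma}\label{lem:T3}
$\Qcsp(\Q;T_3)$ is PSPACE-hard.
\end{lemma}

\begin{proof}
We have $x\le y\equiv\exists z\,T_3(x,y,z)$. The formula $\exists w,y',z'\,(w\le x\wedge y\le y'\wedge z\le z'\wedge T_3(w,y',z'))$ defines $x\ge\min(y,z)$, and by iteration we get longer minima. Next, $G_\le(t,y,u)$ is defined by
\[\exists w,t',y'\,\big(T_3(w,t,t')\wedge T_3(w,y,y')\wedge w\ge\min(t,y)\wedge w\ge\min(u,t',y')\big),\]
because $w=\min(t,y)$, and one of $t',y'$ equals $w$ exactly if $t\ne y$.

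Let the matrix be in 3-CNF, and quantify $p$ existentially and outermost. Represent $\xi_i$ and $\neg\xi_i$ by existential variables $u_i,u_i'$ with $T_3(p,u_i,u_i')$; the true literal is the one equal to $p$. A clause says that $p$ is at least the minimum of its three literals. If $\xi_i$ is universal, precede $u_i,u_i'$ by $\forall y_i$ and add $y_i\le u_i\wedge G_\le(p,y_i,u_i)$. Then $y_i=p$ makes $\xi_i$ true, $y_i>p$ makes it false, and $y_i<p$ leaves the choice to EP.
\end{proof}

\begin{lemma}\label{lem:conp}
Let $\Gamma$ contain $<$. Then $\Qcsp(\Gamma)$ is coNP-hard in each of the following cases.
\begin{enumerate}
\item[(a)] $\Gamma$ defines $\Du$ or $\Dd$.
\item[(b)] $\Gamma$ defines $G_\le$ and a relation $R$ with disjoint sets of variables $M_1,M_2$ such that $R$ admits that $M_1$ is constant and $M_1<M_2$, admits that $M_2$ is constant, but does not admit that both sets are constant.
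\end{enumerate}
\end{lemma}

\begin{proof}
We reduce from the unsatisfiability of a CNF. The prefix is $\exists t,f\,\forall\bar y\,\exists\dots$, and we impose $t<f$.

(a) Let the clauses be indexed by $j\in\mathbb Z_k$. Add $\Du(t,y_i,u_j,u_{j+1})$ if clause $j$ contains $\xi_i$, and $\Du(f,y_i,u_j,u_{j+1})$ if it contains $\neg\xi_i$. UP can force a cycle on the $u_j$ exactly if the CNF is satisfiable. Otherwise EP orders the $u_j$ suitably above all other values. The case of $\Dd$ is dual.

(b) Take one variable $y_\ell$ per literal. Let $C_1$ say that every clause has a literal with $y_\ell=t$. Let $C_2$ say that for each $i$, one of the two literals of $\xi_i$ has $y_\ell=f$. Both tests can hold together exactly if the CNF is satisfiable. Using Lemma~\ref{lem:tests}, impose $R$, together with $u\ge t\wedge(C_1\Rightarrow u\le t)$ for $u\in M_1$ and $u\ge f\wedge(C_2\Rightarrow u\le f)$ for $u\in M_2$. If both tests hold, EP loses. If $C_1$ fails, she puts $M_2$ at $f$ and everything above $t$. If $C_2$ fails, she puts $M_1$ at $t$ and $M_2$ above $f$.
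\end{proof}

\section{Structural Characterizations}

\subsection{Languages that do not define the order}

We prove Theorem~\ref{thm:order} after three lemmas.

\begin{lemma}\label{lem:disj}
Suppose that $\Gamma$ is not an equality language, and defines $x=y\vee x=z$ or $x=y\vee x=z\vee y=z$. Then $\Qcsp(\Gamma)$ is PSPACE-hard.
\end{lemma}

\begin{proof}
By Yablonskii's lemma~\cite{Yab}, an operation that depends on two arguments and takes at least three values violates the second relation. So the surjective polymorphisms of that relation are essentially unary. An equality language defines every relation preserved by its surjective polymorphisms~\cite{BC}, so the second relation defines the first. In the presence of the first, all polymorphisms are essentially unary, and every relation with an existential positive definition is definable~\cite[Chapter 6]{Book}.

After identifying variables in a relation of $\Gamma$, we obtain a relation $R$ that contains some but not all injective tuples. Consider the formulas $x_i=x_j$ for $i\ne j$, and $R(\sigma\bar x)$ for all permutations $\sigma$. None of them is valid, but their disjunction is. Splitting a minimal valid subdisjunction gives $\theta_0,\theta_1$ such that $\theta_0\vee\theta_1$ is valid and neither part is.

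Given a quantified 3-CNF, start with $\forall t\forall f$. Replace an existential $\xi_i$ by $\exists u_i$, and its literals by $u_i=t$ and $u_i=f$. Replace a universal $\xi_i$ by $\forall\bar x_i$, and its literals by $\theta_1(\bar x_i)$ and $\theta_0(\bar x_i)$. The clauses become definable relations of finitely many kinds. At least one literal of each universal variable holds. UP can make a prescribed one fail, and can choose $t\ne f$. Hence the truth value is preserved.
\end{proof}

The next lemma concerns the relation $N(x,y,z)\equiv(y=z\vee x<\{y,z\})$, which was introduced, with its arguments in another order, in~\cite{BGR}.

\begin{lemma}\label{lem:N}
If $\Gamma$ defines $N$, then $\Qcsp(\Gamma,<)$ reduces to $\Qcsp(\Gamma)$.
\end{lemma}

\begin{proof}
Start the new instance with $\forall t\forall f$, and write $x\lhd x'$ for $N(x,x',t)\wedge N(x,x',f)$. Replace $<$ by $\lhd$. Replace each $\forall y$ by $\exists p\forall y'\exists y$, with the constraints $N(p,y',y)$ and $x\lhd p$ for all earlier original variables $x$.

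If $t\ne f$, then $x\lhd x'$ implies $x<x'$. UP can then force $y$ to take any value below $p$, and hence any position relative to the earlier original variables. So the new instance implies the old one. Conversely, EP can play a winning strategy for the old instance below $\min(t,f)$, where $x<x'$ implies $x\lhd x'$. She sets $y=y'$ if $y'\le p$, and chooses $y$ between $p$ and $\min(t,f)$ otherwise.
\end{proof}

Call a relation \emph{trivial} if it is empty or a conjunction of equalities, and \emph{full} if it contains all tuples.

\begin{lemma}\label{lem:ternary}
If all definable relations of arity at most three are trivial, then all definable relations are trivial.
\end{lemma}

\begin{proof}
Let $R$ be a counterexample of minimal arity. It entails no equality, so its proper projections are full. If $R$ contains all non-injective tuples, then universal quantification of one variable gives a smaller counterexample.

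So some identification $x=y$ in $R$ gives a non-empty trivial relation that is not full. That is, $R$ entails $x=y\Rightarrow a=b$ for some further equality $a=b$. The four variables are distinct, since ternary projections are full. Project to them, and let
\[R'(x,y,b,b')=\exists a\,(R(a,x,y,b)\wedge R(a,x,y,b')).\]
This relation contains all tuples with $b=b'$, and entails $x=y\Rightarrow b=b'$.

Suppose that $R'$ admits $b\ne b'$. Then its projection to $(x,b,b')$ is full. So $R'(x,y,x,b')$ contains all tuples with $b'=x$ and some with $b'\ne x$, and is full. But it entails $x=y\Rightarrow b'=x$, a contradiction.

Thus $b$ is a function of $(a,x,y)$, and so equals one of them. By fullness, $R$ has a tuple with $a<x<b$, where necessarily $b=y$. It also has a tuple with $b<x<y$, where necessarily $b=a$. Both satisfy $a<x<y$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
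We may assume that $\Gamma$ does not define $<$. We are done whenever $\Qcsp(\Gamma)$ is PSPACE-hard. If $\Gamma$ defines $\ne$, this is the case by Proposition~\ref{prop:bk}(a), applied to $(\Gamma,\ne)$, and Lemma~\ref{lem:betw}. So assume that it does not.

\emph{Case 1: $\Gamma$ defines $\le$.} We claim that $\Gamma$ is positive. Otherwise, after identifying variables, some relation $R$ contains a tuple $x_1<\dots<x_n$, but not the tuple obtained by merging $x_i$ and $x_{i+1}$. The formula $\forall w\exists x_1\,(x_1\le w\wedge R)$ says that $R$ holds with $x_1$ below all other variables. Eliminate $x_1,\dots,x_{i-1}$ in this way, and $x_n,\dots,x_{i+2}$ dually. The remaining binary relation is $<$ or $\ne$, a contradiction. By Proposition~\ref{prop:known}(c), either $\Qcsp(\Gamma)$ is PSPACE-hard, or $(\Gamma,<)$ is preserved by $\min$ or its dual and both problems are in P.

\emph{Case 2: all definable binary relations are trivial.} By Lemma~\ref{lem:ternary} there is a non-trivial definable ternary relation $R$. Its binary projections are full, and each identification of two variables gives either the full relation or equality.

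Suppose first that $R$ is positive. If it is an equality relation, it is one of those in Lemma~\ref{lem:disj}, up to the order of arguments. If it is a conjunction of clauses $z\ge\min(x,y)$, then for any one of its clauses, setting $x=y$ defines $x\le z$. This is excluded, as is the dual case. Otherwise Proposition~\ref{prop:known}(c) gives PSPACE-hardness.

Now suppose that $R$ is not positive. Call a ternary relation $K$ \emph{conditional} if $K(x,x,z)$ is equivalent to $z=x$. Call it \emph{rising} if moreover it admits $x<y<z$, and \emph{falling} if it admits $z<x<y$. Merging two adjacent values of some injective tuple leads out of $R$. So, up to duality and the order of arguments, $R$ is rising. No falling relation $K$ is definable, since
\[\forall z\exists u,v\,(R(x,y,u)\wedge R(y,u,v)\wedge K(u,v,z))\]
would hold for $x<y$ and fail for $x=y$. Hence every definable conditional relation entails $z\ge\min(x,y)$. Also $R(x,y,y)$ is full, since otherwise $R$ would be falling with its arguments in the order $(y,z,x)$.

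If $R(x,y,x)$ defines equality, then $R$ is also conditional in the order $(x,z,y)$, and so entails $y\ge\min(x,z)$. Its tuples with $y\ne z$ are then injective, with $x$ least. Since the projection to $(y,z)$ is full, $R=N$.

Otherwise $R$ contains all tuples with $z\in\{x,y\}$. Suppose that it admits $z$ strictly between $x$ and $y$. Then
\[K(x,y,z)=\exists u,v\,(R(x,y,u)\wedge R(x,y,v)\wedge R(u,v,z))\]
defines $z\ge\min(x,y)\wedge(x=y\Rightarrow z=x)$, and $K(x,y,z)\wedge K(x,z,y)$ defines $N$. In both cases Lemma~\ref{lem:N} applies.

Finally, suppose that $z$ is never strictly between $x$ and $y$. Consider
\[\exists u\,(R(x,y,z)\wedge R(x,y,u)\wedge R(z,u,x)\wedge R(z,u,y)).\]
It holds if $z\in\{x,y\}$. Conversely, it forces $\min(z,u)=\min(x,y)$. If $z\notin\{x,y\}$, then $x\ne y$ and $\max(x,y)$ lies strictly between $u$ and $z$, which is impossible. So it defines $z=x\vee z=y$, and Lemma~\ref{lem:disj} applies.
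\end{proof}

\subsection{Languages preserved by $\lele$}

In this subsection $\Gamma$ contains $<$ and is preserved by $\lele$. The first lemma is close to the analysis of the Ord-Horn border in~\cite{BR}.

\begin{lemma}\label{lem:OH}
If $\Gamma$ defines $G_>$ but not $\Hd$, then all definable relations are Ord-Horn.
\end{lemma}

\begin{proof}
Otherwise there are a definable $R$ and a tuple $a\notin R$ that satisfies all Ord-Horn clauses entailed by $R$. Identify the variables that are equal in $a$. Then $R$ is non-empty and entails no inequality violated by $a$. By Observation~\ref{obs}(c), $R$ entails $x\ge\min Z$ for some variable $x$ and some set $Z$ of variables above $x$ in $a$. Take $Z$ minimal. It has at least two elements, so we can split it into non-empty parts $Z_1,Z_2$.

The projection of $R\wedge x<u\wedge Z_1>v\wedge Z_2>w$ to $(u,v,w)$ entails $u>\min(v,w)$. It contains all tuples with $u>v$: take a tuple with $x<Z_2$, move the values up to $x$ into $(v,u)$, and make the others large. By symmetry it equals $u>\min(v,w)$. But then $\{u,v\}<t\wedge\exists w\,(G_>(t,y,w)\wedge u>\min(w,v))$ defines $\Hd$.
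\end{proof}

The next lemma is our main tool. It shows that if an equality which UP is free to choose affects another level, then one of the relations $G_>$, $\Du$, $\Dd$, $\Hu$, $\Hd$ is definable.

\begin{lemma}\label{lem:key}
Let $R$ be definable and admit both $y<t$ and $y>t$. Let $x\notin\{t,y\}$ be a variable, and $Z$ a set of variables other than $x,t,y$.
\begin{enumerate}
\item[(a)] If $R$ admits $y=t$ and admits $x<\{t,y\}$, but not $x<y=t$, then $G_>$ is definable.
\item[(b)] If $R$ admits $x<y=t$ and admits $x<Z\cup\{t,y\}$, but not $x<y=t\wedge x<Z$, then $\Dd$ is definable. If $R$ also admits $y<Z\cup\{t\}$, then $\Hd$ is definable.
\item[(c)] If $R$ admits $y=t<Z\cup\{x\}$ and admits $x<Z$, but not $y=t\wedge x<Z$, then $\Du$ is definable. If $R$ also admits $\{x,t\}<y<Z$, then $\Hu$ is definable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Project $R\wedge x<u$ to $(t,y,u)$. For $y=t$ this holds exactly if $u>t$. For $y\ne t$, combine a tuple with $x<\{t,y\}$, at the variables up to $x$, with a tuple that orders $t$ and $y$ as required. Then $x$ can be made arbitrarily small.

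For (b) and (c), let $F(t,y,u,v)$ be the projection of $R\wedge x<u\wedge Z>v$.

(b) Let $u,v<t$. For $y=t$, the formula $F$ forces $x\ge\min Z$ and so $u>v$. Conversely, if $u>v$, take a tuple with $x<y=t$ and move all values below $t$ into $(v,u)$. For $y\ne t$ we obtain, as in (a), a tuple with $x<Z\cup\{t,y\}$ and the required order of $t$ and $y$. Moving $x$ down and $Z$ up shows that $F$ holds whenever $v<\min(t,y)$. This gives $\Dd$. Under the additional assumption we can have $x<y<Z\cup\{t\}$. So $F$ also holds for $y<t$ and all $v<t$, which gives $\Hd$.

(c) Let $u,v>t$. For $y=t$, the formula $F$ is again equivalent to $u>v$; here we move all values above $t$ into $(v,u)$. For $y\ne t$, refine a tuple with $y=t<Z\cup\{x\}$ so that $t$ and $y$ are in the required order. Then combine it, at the variables up to $t$ and $y$, with a tuple satisfying $x<Z$. We get $\{t,y\}<x<Z$, so $F$ holds whenever $u>\max(t,y)$. This gives $\Du$. A tuple with $\{x,t\}<y<Z$ covers the remaining case $t<u\le y$.
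\end{proof}

We will show that UP's equalities create no further equalities under either of the following conditions.
\begin{enumerate}
\item[(A)] $\Gamma$ is tame and defines both $G_<$ and $G_>$.
\item[(B)] $\Gamma$ defines none of $G_>$, $G_\le$, $\Du$, $\Dd$.
\end{enumerate}
Under (A), all definable relations are Ord-Horn by Lemma~\ref{lem:OH}, so we may use duality. Moreover, neither $G_\le$ nor $G_\ge$ is definable.

\begin{lemma}\label{lem:merge}
Assume (A) or (B). Let $R$ be definable and admit each of $y<t$, $y=t$, $y>t$. Then every equality entailed by $R\wedge y=t$ follows from $y=t$ and the equalities entailed by $R$.
\end{lemma}

\begin{proof}
Identify variables so that $R$ has an injective tuple. By refinement, it has injective tuples with both orders of $t$ and $y$. Let $b$ be a generic tuple of $R\wedge y=t$, and suppose that $b$ satisfies a further equality.

Suppose first that $b(r)=b(r')\ne b(t)$ for distinct $r,r'$. Under (B), this contradicts Lemma~\ref{lem:key}(b) or (c), with $\{x\}\cup Z=\{r,r'\}$ and $b$ refined by an injective tuple. Under (A), assume by duality that $b(r)>b(t)$. Then the projection of $R\wedge G_>(r,r',u)\wedge r>v\wedge t<\{u,v\}$ is $\Hu(t,y,u,v)$. Indeed, $y=t$ forces $u>r>v$ and allows $r$ to take any value above $t$. For $y\ne t$, a refinement of $b$ has $r\ne r'$ above $t$ and $y$, so $r$ can be large.

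So $b(r)=b(t)$ for some third variable $r$. Let $K(t,y,r)$ be the projection of $R$. It contains the constant tuples and entails $y=t\Rightarrow r=t$. Under (B), it entails $r\ge\min(t,y)$ by Lemma~\ref{lem:key}(a). Under (A), suppose that $K$ admits both $r<\{t,y\}$ and $r>\{t,y\}$. Then it contains all injective tuples by Observation~\ref{obs}(e), and the formula $\exists r,r'\,(K(t,y,r)\wedge K(t,y,r')\wedge K(r,r',u))$, taken from~\cite{W21}, defines $G_=$. So by duality we may again assume that $K$ entails $r\ge\min(t,y)$.

Now $K$ has an injective tuple with $t$ least and one with $y$ least. Combining them gives $t<y<r$ and $y<t<r$. We claim that $\le$ is definable. If $K$ entails $y\le r$, take the projection to $(y,r)$. Otherwise $K$ contains $t<r<y$. It then excludes $y=r<t$, which could be refined to $r<y<t$. Consequently $\exists y\,(K(t,y,r)\wedge K(t,r,y))$ defines $t\le r$. Finally, $\exists r\,(K(t,y,r)\wedge u\le r)$ defines $G_\le$, a contradiction.
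\end{proof}

An instance is \emph{reduced} if $\phi$ has an injective solution. By Proposition~\ref{prop:bk}(c), we can compute the equalities entailed by $\phi$ in polynomial time. If $\phi$ is unsatisfiable, or entails that a universal variable equals an earlier one, the instance is false. Otherwise we obtain an equivalent reduced instance by replacing each variable by the first one in its class.

Put $\cP_l=\bigwedge_{j\ge l}R_j$, so that $\cP_n=\phi$ and $\cP_0=\cP$. If $v_{l+1}$ is existential, then $\cP_l=\cP_{l+1}$. If it is universal, then by Observation~\ref{obs:moves},
\begin{equation}\label{eq:step}
\cP_l=\cP_{l+1}\wedge\bigwedge\nolimits_m R_{l+1}^m.
\end{equation}
When we analyse the right-hand side, we write $R_{l+1}(V_l,y')$ with a new variable $y'$.

\begin{lemma}\label{lem:generic}
Assume (A) or (B), and consider a true reduced instance. For every history $E$ of equalities, $\cP\wedge E$ entails only the equalities that follow from $E$. Moreover, EP can continue any injective initial part of a valid play to a valid play without ever choosing an earlier value.
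\end{lemma}

\begin{proof}
We show by downward induction that $\cP_l$ has an injective tuple. Let $v_{l+1}$ be universal, let $a\in\cP_{l+1}$ be injective, and let $b\in\cP$. Extend $a$ by $a(y')=a(v_{l+1})$. Extend $b$ by $y'<V$ or by $y'>V$, and refine by $a$. This gives one injective tuple of $\cP_{l+1}$ that satisfies both conjuncts of \eqref{eq:step} for the strict moves.

Add the conjuncts for the moves $y'=t$ one at a time. If $S$ is the current conjunction, then $S\wedge R_{l+1}(V_l,y')$ has an injective tuple, and $b$ shows that it admits $y'<t$, $y'=t$ and $y'>t$. By Lemma~\ref{lem:merge}, the next conjunction has an injective tuple.

Since $\cP$ admits all histories, Lemma~\ref{lem:merge} also lets us add the equalities of $E$ one at a time. For the last claim, EP takes a valid continuation and refines it by a generic tuple of $\cP\wedge E$, where $E$ records UP's equalities so far.
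\end{proof}

\section{Tractability Results}\label{sect:tract}

\subsection{Languages preserved by $\mi$}

\begin{theorem}\label{thm:mi}
There is a polynomial-time algorithm for instances of bounded arity in which every constraint is preserved by $\pp$ and has, on every set of its variables, min-sets that are closed under non-empty intersections. In particular, $\Qcsp(\Gamma)$ is in P if $\Gamma$ is preserved by $\mi$.
\end{theorem}

\begin{proof}
Let $M\subseteq W\subseteq V$. Call $M$ \emph{$W$-admissible} if, for every constraint whose set of variables $Z$ meets $M$, the set $M\cap Z$ is a min-set of the constraint on $W\cap Z$. For $x\in W$, consider the following Boolean game. The set $M$ contains $x$ and no earlier variable. For each later variable of $W$ in turn, its owner decides whether it belongs to $M$. We call $x$ \emph{free in $W$} if EP can ensure that $M$ is $W$-admissible.

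Admissibility is a Horn condition, so freeness is decidable in polynomial time~\cite{KKF}. If $x$ is free in $W$, then it is free in every subset of $W$ that contains it.

An \emph{obstruction} is a pair $(W,x_0)$ such that $x_0$ is universal or is the first variable of $W$, $x_0\in W$ is not free in $W$, and no existential variable of $W$ after $x_0$ is free in $W$. For given $x_0$, the largest candidate for $W$ can be computed. Start with $V$ if $x_0$ is universal, and with the variables from $x_0$ onwards otherwise. Then repeatedly delete free existential variables after $x_0$. It remains to show that the instance is false if and only if there is an obstruction.

Given an obstruction, UP plays $x_0$ below all earlier values if it is universal. From then on, let $x$ be the first variable of $W$ with the least value so far. UP plays each variable of $W$ equal to $x$ or above it, following his winning strategy in the Boolean game for $x$. Thus $x$ is always $x_0$ or a later existential variable. In the end the min-set on $W$ is not admissible, so a constraint fails.

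Conversely, let the instance be false. Suppose that $\phi$ is unsatisfiable. Then some non-empty $W$ has no non-empty admissible subset, since otherwise we could remove admissible sets one by one and obtain a solution by Observation~\ref{obs}(a). This $W$ gives an obstruction.

Otherwise, take the largest $j$ with $R_{j-1}$ empty. Then $y=v_j$ is universal. If $\{y\}$ is not a min-set of $R_j$ on $V_j$, put $W_j=V_j$ and $x_0=y$. If it is, start with $S=V_{j-1}$. As long as possible, remove from $S$ a non-empty set $M$ such that both $M$ and $M\cup\{y\}$ are min-sets of $R_j$ on $S\cup\{y\}$. If this exhausted $S$, the removed sets would be the levels of a tuple of $R_{j-1}$, by Observation~\ref{obs}(a). So it stops at a non-empty $S$. Put $W_j=S\cup\{y\}$, and let $x_0$ be the first variable of $S$.

For $l\ge j$, obtain $W_{l+1}$ from $W_l$ by adding $v_{l+1}$ if it is universal or $R_{l+1}$ entails $v_{l+1}\ge\min W_l$. Let $W=W_n$. By induction and Observation~\ref{obs}(a), each $R_l$ has a tuple $b$ with $V_l\setminus W_l<W_l$.

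\emph{Claim.} Let $l\ge j$, and let $\emptyset\ne M\subseteq W_l$ be a position from which EP wins the rest of the Boolean game on $W$. Then $M$ is a min-set of $R_l$ on $W_l$.

We use downward induction. Let $a$ arise from $b$ by moving $M$ to a new level directly below $W_l\setminus M$. For $l=n$, the tuple $a$ satisfies every constraint by Observation~\ref{obs}(a). If $v_{l+1}$ is existential, apply the induction hypothesis to the next position and project. If $v_{l+1}$ is universal, then $M$ and $M\cup\{v_{l+1}\}$ are both min-sets of $R_{l+1}$ on $W_{l+1}$. In any extension of $a$ to $v_{l+1}$, this verifies the condition of Observation~\ref{obs}(a) for the level containing $M$. For each other level it is verified by a suitable extension of $b$, and all those lie in $R_{l+1}$. So $a\in R_l$, proving the claim.

By the claim, no existential $v_l\in W$ with $l>j$ is free, since $\{v_l\}$ is not a min-set of $R_l$ on $W_l$. In the first case above, $y$ is not free for the same reason. In the second, a free variable of $S$ would lead to a position $M\subseteq S$ such that both $M$ and $M\cup\{y\}$ are winning. Then $M$ could have been removed. So $(W,x_0)$ is an obstruction.
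\end{proof}

\subsection{Membership in coNP}

For the rest of this section, $\Gamma$ contains $<$ and is preserved by $\lele$.

\begin{theorem}\label{thm:conp}
If $\Gamma$ is tame, then $\Qcsp(\Gamma)$ is in coNP.
\end{theorem}

We will compute a winning strategy for EP under the promise that there is one. The \emph{comparison problem} is the following: given a true instance in which $v_1$ and $v_2$ are existential, decide whether $\cP$ entails $v_2\ge v_1$.

\begin{lemma}\label{lem:strategy}
If the comparison problem can be solved in polynomial time, then $\Qcsp(\Gamma)$ is in coNP.
\end{lemma}

\begin{proof}
Suppose that EP has to choose $x=v_{l+1}$ in a position $a\in R_l$. Quantify $V_l$ existentially, and add constraints that fix the order type of $a$. This gives a true instance, so she can find out which inequalities between $x$ and $V_l$ are entailed.

Let $\alpha$ be the largest value of $a$ such that $x\ge\alpha$ is entailed. If there is none, she plays below all values. If $x\le\alpha$ is entailed, she plays $\alpha$. Otherwise she plays directly above $\alpha$. This keeps her in $R_{l+1}$: some extension has $x$ below the next value, and if it has $x=\alpha$, we refine it by an extension with $x>\alpha$.

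With a clock, this strategy runs in polynomial time on all instances, and it wins on the true ones. So an instance is false if and only if some sequence of UP's choices beats this strategy.
\end{proof}

\begin{lemma}\label{lem:one}
If $\Gamma$ defines none of $G_>$, $\Hu$, $\Hd$, then the comparison problem can be solved in polynomial time.
\end{lemma}

\begin{proof}
Let $Z_0$ consist of $v_1$ and all universal variables, and let $Z_0\subseteq W\subseteq V$. An \emph{escape} from $W$ is a min-set $M$ of $\phi$ on $W$ whose first variable $x$ is not in $Z_0$, and which contains all universal variables after $x$. Whether there is an escape with a given first variable is an instance of $\Csp(\Gamma,\le)$. Call $W$ a \emph{trap} if it has no escape.

An escape from $W$ restricts to an escape from every smaller set that contains $Z_0$ and its first variable. So we find the largest trap by starting with $V$ and repeatedly deleting first variables of escapes. We show that $\cP$ entails $v_2\ge v_1$ if and only if $v_2$ lies in a trap.

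Suppose that $v_2\in W$ and that a valid play starts with $v_2<v_1$. Let UP always play the least value taken so far on $W$. The final min-set on $W$ is an escape, so $W$ is not a trap.

For the converse, let $W$ be the set of all $w$ such that $\cP$ entails $w\ge\min Z_0$, and let $L=V\setminus W$. If $\cP$ entails $v_2\ge v_1$, then $v_2\in W$. So it suffices to show that $W$ is a trap. Suppose that $M$ is an inclusion-minimal escape, with first variable $x$. Let $W'=W\setminus M$, and let $E$ be the history that sets all universal variables after $x$ equal to $x$.

\emph{Step 1: $\cP\wedge E$ entails that $M$ is constant.} Let UP play, after $x$, always the least value taken so far on $M$. Let $c$ be a resulting valid play, and $M_0$ its min-set on $M$. Refining a solution that witnesses the escape $M$ by $c$ shows that $M_0$ is an escape. So $M_0=M$. Now if a tuple of $\cP\wedge E$ were not constant on $M$, its initial part up to the first deviation would follow this strategy of UP. It could then be continued to such a play $c$, a contradiction.

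\emph{Step 2: $\cP\wedge E$ has a tuple $b$ with $L<W$.} Let $z\in L$. Then $\cP$ admits $z<Z_0$, and hence $z<Z_0\cup\{x\}$. Add the equalities $y=x$ of $E$ one at a time. Before $y=x$ is added, the current relation admits $y=x$, $y>x$, and $y<(Z_0\setminus\{y\})\cup\{x\}$, since UP can arrange each of these. By Lemma~\ref{lem:key}(a) and (b), the relation continues to admit $z<Z_0\cup\{x\}$. Now apply Observation~\ref{obs}(d).

\emph{Step 3: every $\cP_l$ admits that $M$ is constant and $M<W'$.} This holds for $l=n$, and we use downward induction. Let $y=v_{l+1}$ be universal, and let $a\in\cP_{l+1}$ be a witness. Extend it by $a(y')=a(y)$, so that it satisfies $R_{l+1}(V_l,y')$. Then $a(y')\ge a(x)$, with equality if $x\in V_l$.

Let $m$ be $y'<V$, or $y'>V$, or, if $x\in V_l$, the move $y'=x$. Let $b^m$ be the corresponding extension of $b$. Combine $b^m$ with $a$ at $L$, including $y'$ in the lower part if $m$ is $y'<V$. Combine the result with $b^m$ at the variables up to $M$. The outcome satisfies $m$, is constant on $M$, and has $L<M<W'$. Its order type on $V$ does not depend on $m$. Let $S$ be the conjunction of $\cP_{l+1}$, the condition that $M$ is constant, and these relations $R_{l+1}^m$. We have shown that $S$ admits $L<M<W'$.

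Now add to $S$ the conjuncts $R_{l+1}^{y'=t}$ for $t\in V_l\setminus M$, one at a time. The tuple $b$ always lies in $S$. By Observation~\ref{obs:moves}, every tuple of $S$ satisfies $R_{l+1}(V_l,y')$ for every new value of $y'$. Apply Lemma~\ref{lem:key} to $S\wedge R_{l+1}(V_l,y')$. If $t\in W'$, use (a) and (b) with $Z=W'\setminus\{t\}$. If $t\in L$, use (c) with $Z=W'$. In both cases $b$ provides the required tuple with $y'=t$, and a tuple of $S$ with $L<M<W'$ provides the others. So the new conjunction admits $x<W'$. Combining $b$ with such a tuple at $L$ restores $L<M<W'$. By \eqref{eq:step}, this completes the induction.

Step 3 for $l=0$ gives a valid play in which $x$ is below all earlier variables of $W$. Continue its initial part up to $x$, with UP playing above $x$. This gives a valid play with $x<Z_0$, contradicting $x\in W$.
\end{proof}

\begin{lemma}\label{lem:two}
Under (A), the comparison problem can be solved in polynomial time.
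\end{lemma}

\begin{proof}
We may assume that the instance is reduced; if this identifies $v_1$ and $v_2$, the answer is yes. Let $k$ be the maximal arity in $\Gamma$.

A \emph{configuration} $(p,q,A,B)$ consists of distinct variables $p,q$ and disjoint sets $A,B$ of other, universal variables, with $A$ after $p$ and $B$ after $q$. Let $E_A=\bigwedge_{y\in A}y=p$, let $E_B=\bigwedge_{y\in B}y=q$, and let $E=E_A\wedge E_B$. Let $\psi$ be the conjunction of the clauses $E\Rightarrow p>q$, over all configurations with $|A|+|B|\le k$ such that $\phi\wedge E$ entails $p\ge q$. It is computable in polynomial time. We show that $\cP$ admits $v_2<v_1$ if and only if the instance with the same prefix and the matrix $\psi\wedge v_2<v_1$ is true. The latter is decidable in polynomial time by Proposition~\ref{prop:known}(d).

In every clause of $\psi$, the later of $p$ and $q$ is existential, since otherwise $\cP\wedge E$ would admit $p<q$. So if $\cP$ admits $v_2<v_1$, the strategy of Lemma~\ref{lem:generic} satisfies $\psi$.

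For the converse we use the following consequence of Lemma~\ref{lem:key}(b), and its dual.
\begin{enumerate}
\item[$(*)$] Let $R$ be definable and admit each of $y>t$, $y<\{t,q\}$, and $q<p<y=t$. If $R\wedge y=t$ entails $p\ge q$, then so does $R$.
\end{enumerate}
Indeed, otherwise $R$ admits $p<\{q,t,y\}$ by Observation~\ref{obs}(e), and $\Hd$ is definable.

Call a configuration \emph{anchored} if, for each $y\in A$, the relation $\cP$ admits $E$ with $y=p$ replaced by $y<\{p,q\}$, and for each $y\in B$ it admits $E$ with $y=q$ replaced by $y>\{p,q\}$. Let $\Psi_l$ be defined from $\psi$ as $R_l$ is from $\phi$.

\emph{Claim.} If an anchored configuration lies in $V_l$, and $R_l\wedge E$ entails $p\ge q$, then $\Psi_l\wedge E$ entails $p>q$.

The claim for $(v_2,v_1,\emptyset,\emptyset)$ and $l=2$ finishes the proof. By Lemma~\ref{lem:generic}, the generic tuples of $R_l\wedge E$ satisfy only the equalities that follow from $E$. Call $z\in V_l\setminus(\{p,q\}\cup A\cup B)$ \emph{intermediate} if $R_l\wedge E$ entails $p\ge z\ge q$. We use downward induction on $l$ and, for fixed $l$, induction on the number of intermediate variables.

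\emph{Case 1: there is an intermediate $z$.} Using $(*)$ with $t=p$, remove the equalities of $E_A$ one at a time from the premise of $z\ge q$. The three hypotheses of $(*)$ are given by a history, by anchoring, and by a generic tuple. So $R_l\wedge E_B$ entails $z\ge q$. Dually, $R_l\wedge E_A$ entails $p\ge z$. By these two entailments, $(p,z,A,\emptyset)$ and $(z,q,\emptyset,B)$ are anchored. They have fewer intermediate variables, so $\Psi_l\wedge E$ entails $p>z>q$.

\emph{Case 2: there is none.} By Observation~\ref{obs}(e), $R_l\wedge E$ has a generic tuple $b$ in which the level of $p$ is directly above that of $q$. Let $a\notin R_l$ arise by swapping these two levels. Consider an Ord-Horn clause satisfied by $b$ and violated by $a$. Its disequalities are all falsified by $E$. So, together with $E$, the clause entails $p\ge q$.

If $l=n$, apply this to a constraint violated by $a$. Only the at most $k$ equalities of $E$ for variables of that constraint are needed, so a clause of $\psi$ gives the claim. If $v_{l+1}$ is existential, then $R_{l+1}\wedge E$ entails $p\ge q$, and we use the induction hypothesis.

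Let $y=v_{l+1}$ be universal. By Observation~\ref{obs:moves}, $a\notin R_{l+1}^m$ for some move $m$. So $R_{l+1}\wedge E\wedge m$ entails $p\ge q$. If $m$ puts $y$ on the level of $p$ or of $q$, add $y$ to $A$ or to $B$. The new configuration is anchored, since $y$ comes after all its other variables, and the induction hypothesis applies.

For any other move, $R_{l+1}\wedge E$ already entails $p\ge q$, and the induction hypothesis applies again. For a move $y=t$, this is $(*)$ or its dual, with extensions of $b$ as witnesses. For $y<V_l$, we could otherwise combine the extension of $b$, at $\{y\}$, with a tuple satisfying $E\wedge p<q$. The move $y>V_l$ is dual.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conp}]
If $\Gamma$ does not define $G_>$, use Lemmas~\ref{lem:strategy} and~\ref{lem:one}. Otherwise $\Gamma$ is Ord-Horn by Lemma~\ref{lem:OH}. If it does not define $G_<$, the same argument applies to the dual language. In the remaining case (A) holds, and we use Lemmas~\ref{lem:strategy} and~\ref{lem:two}.
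\end{proof}

\subsection{The border between P and coNP-completeness}

\begin{theorem}\label{thm:P}
Suppose that $\Gamma$ does not define $G_>$. If $\Gamma$ defines $\Du$ or $\Dd$, or defines $G_\le$ and is not preserved by $\pp$, then $\Qcsp(\Gamma)$ is coNP-hard. Otherwise it is in P.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:conp}(a), we may assume that neither $\Du$ nor $\Dd$ is definable. For a definable $R$, let $\widehat R$ be the conjunction of all clauses \eqref{eq:pp} entailed by $R$. It is preserved by $\pp$ and has the same min-sets as $R$ on every set of variables. By refinement, these are closed under non-empty intersections.

Let $S$ be definable, and let $e$ be a conjunction of equalities admitted by $S$, of one of two kinds:
\begin{enumerate}
\item[(i)] $e$ is $y=t$, and $S$ admits both $y<t$ and $y>t$;
\item[(ii)] $e$ says that a set $M$ is constant, and $G_\le$ is definable.
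\end{enumerate}
Suppose that $S$ admits $x<Z$. Then $S\wedge e$ admits $x<Z$ in each of the following situations:
\begin{enumerate}
\item[$(\downarrow)$] the variables of $e$ lie in $Z$;
\item[$(\uparrow)$] $S\wedge e$ admits that the variables of $e$ are below $Z\cup\{x\}$.
\end{enumerate}
For (i) this is Lemma~\ref{lem:key}. For (ii), apply that lemma to $S\wedge\bigwedge_{u\in M}(t\le u\wedge G_\le(t,y,u))$ with new variables $t,y$.

\emph{Claim.} Let $a\in\widehat R$. Suppose that $R$ admits the equalities of $a$, and that they split into parts, each within one level, which are of kind (i) or (ii) over $R$ together with any other parts. Then $a\in R$.

We verify the condition of Observation~\ref{obs}(c) from the bottom up. Let $M$ be a level, and $Z$ the set of variables above it. Since $a\in\widehat R$, the relation $R$ admits that $M$ is constant and $M<Z$. Add the equalities above $M$ by $(\downarrow)$. By induction and combination, some tuple of $R$ satisfies all equalities of $a$ and has the lower levels below $M\cup Z$. So we can add the equalities below $M$ by $(\uparrow)$. This proves the claim.

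\emph{Case 1: $G_\le$ is definable.} If $\Gamma$ is preserved by $\pp$, Theorem~\ref{thm:mi} applies. Otherwise there are a relation $R$ of $\Gamma$ and a tuple $a\in\widehat R\setminus R$. By the claim, $R$ does not admit the equalities of $a$. Take a minimal family of levels $M_1<\dots<M_r$ of $a$ that cannot all be constant in $R$. As $a\in\widehat R$, we have $r\ge2$. Let $S$ be $R$ with $M_3,\dots,M_r$ constant. By minimality, $S$ admits that $M_2$ is constant. Since $a\in\widehat R$, repeated use of $(\downarrow)$ shows that $S$ admits that $M_1$ is constant and $M_1<M_2$. Now Lemma~\ref{lem:conp}(b) applies.

\emph{Case 2: $G_\le$ is not definable.} Then (B) holds. We use the following algorithm.
\begin{enumerate}
\item Make the instance reduced, or reject if this shows it to be false.
\item Reject unless every constraint admits every history on its own variables.
\item Replace each constraint $R$ by $\widehat R$. Add $x\ne v$ for each existential variable $x$ and each earlier variable $v$. Decide the resulting instance by Theorem~\ref{thm:mi}.
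\end{enumerate}
The arity is bounded, so this takes polynomial time. True instances are accepted by Lemma~\ref{lem:generic}.

Suppose that the algorithm accepts, and let EP follow a winning strategy for the instance of step (3). Let $a$ be the restriction of a resulting play to the variables of a constraint $R$. In every level of $a$, all variables but the first are universal. So the equalities of $a$ are generated by moves $y=t$, where $t$ is the first variable of the level. By step (2), these moves are parts of kind (i). The claim gives $a\in R$, so the original instance is true.
\end{proof}

With these results in hand, we can finish the classification.

\begin{proof}[Proof of Theorems~\ref{thm:borders} and~\ref{thm:main}]
The first item of Theorem~\ref{thm:borders} is Proposition~\ref{prop:known}(a) together with Theorem~\ref{thm:mi}. The third follows from Proposition~\ref{prop:bk}(b) and Theorem~\ref{thm:hard}.

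For the second, tameness is self-dual, so we may assume that $\Gamma$ is preserved by $\lele$. The problem is in coNP by Theorem~\ref{thm:conp}. If $G_>$ is not definable, Theorem~\ref{thm:P} says whether it is in P or coNP-hard. Otherwise $\Gamma$ is Ord-Horn by Lemma~\ref{lem:OH}, and the dichotomy of~\cite{RSW}, Proposition~\ref{prop:known}(e), applies.

Theorem~\ref{thm:main} is Proposition~\ref{prop:known}(b) for equality languages. For all other languages it follows from Theorems~\ref{thm:order} and~\ref{thm:borders}.
\end{proof}

\section{Discussion}

The classification settles several questions from the literature.
\begin{itemize}
\item The operation $\mi$ makes the QCSP tractable, as asked in~\cite{BCW} and in Question 2 of~\cite{RSW}. So each of the six maximal tractable classes for the CSP given by $\min$, $\mi$, $\mx$ and their duals remains tractable with quantifiers.
\item It was asked in~\cite{BCW} how hard the QCSP is outside the tractable classes for the CSP. If $\Gamma$ is not an equality language and is preserved by none of $\min$, $\mi$, $\mx$, $\lele$ and their duals, then it is PSPACE-complete.
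\item Every Ord-Horn QCSP is in coNP or PSPACE-complete. This answers Question 1 of~\cite{RSW}.
\item The relation $T_3$ is preserved by $\pp$ and has a PSPACE-complete QCSP. So preservation by $\pp$ does not give membership in NP, unless $\mathrm{NP}=\mathrm{PSPACE}$. This answers Question 3 of~\cite{RSW}.
\end{itemize}

Within the languages preserved by $\lele$, our borders are stated in terms of definability with both quantifiers. We have not shown that they can be recognized effectively.

\begin{question}
Is it decidable whether a given language preserved by $\lele$ is tame?
\end{question}

Our reductions use an unbounded number of quantifier alternations. For equality languages, bounding this number can lower the complexity from PSPACE to coNP~\cite{ZMW}.

\begin{question}
What is the complexity of temporal QCSPs with a fixed number of quantifier alternations?
\end{question}

\end{document}
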